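\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Res}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\title[Convex inclusions with identical measurements]{On nonuniqueness of convex inclusions in the inverse conductivity problem with one measurement}
\author{Claude}
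\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded Lipschitz domain containing an unknown inclusion $D$ of known constant conductivity $k\neq1$. A nonconstant voltage $f$ produces the potential
\[
\begin{cases}
\nabla\cdot\big((1+(k-1)\chi_D)\nabla u\big)=0 & \mbox{in}\ \ \Omega,\\
u=f & \mbox{on}\ \ \partial\Omega,
\end{cases}
\]
and one measures the current $\partial_\nu u$ on $\partial\Omega$. We prove that this measurement does not in general determine a convex inclusion, even locally. For every $\Omega$ and every $k$ there are continuous families of strictly convex inclusions, with arbitrarily many parameters and of any prescribed finite smoothness, that all give the same current. The same family works for two independent voltages if $n=3$, and for any prescribed number of them if $n\geq4$. The proof approximates a local solution of the transmission problem by global ones and removes the error by moving the interface. The number of free parameters comes from an index theorem that counts critical points of the interior potential.
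\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega$ be a bounded Lipschitz domain in $\R^n$, let $k>0$, $k\neq1$, and let $D\Subset\Omega$ be open. Put $\sigma_D=1+(k-1)\chi_D$. For $f\in H^{1/2}(\partial\Omega)$ let $u\in H^1(\Omega)$ solve
\begin{equation}\label{eq:eit}
\begin{cases}
\nabla\cdot(\sigma_D\nabla u)=0 & \mbox{in}\ \ \Omega,\\
u=f & \mbox{on}\ \ \partial\Omega,
\end{cases}
\end{equation}
and write $\mathcal N_Df=\partial_\nu u|_{\partial\Omega}$. Isakov \cite{Isa88} proved that the whole operator $\mathcal N_D$ determines a Lipschitz inclusion with connected complement. The \emph{inverse conductivity problem with one measurement} asks whether $D$ is already determined by $k$ and one pair $(f,\mathcal N_Df)$ with $f$ nonconstant. Some restriction on $D$ is needed, since a spherical shell and a suitable concentric ball respond identically to a uniform field. The traditional restriction is convexity. One reason is that in the limit $k\to1$ with a uniform field the question becomes the inverse problem of potential theory, where convex bodies are determined by Novikov's theorem \cite{Nov}.

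The known uniqueness theorems cover special shapes. Friedman and Isakov \cite{FI} proved uniqueness among convex polygons and polyhedra with $\diam D<\dist(D,\partial\Omega)$, for arbitrary nontrivial data. Barcel\'o, Fabes and Seo \cite{BFS} removed the distance condition for specially chosen data, and Seo \cite{Seo} determined polygons from two measurements. Unions of discs and convex cylinders were treated in \cite{IP}, and balls in $\R^3$, again for arbitrary nontrivial data, in \cite{KS}. Stability for polygons was studied in \cite{LT,Hanke}, and smooth inclusions near points of high curvature in \cite{LTY}. In the plane, local uniqueness holds when the gradient of the potential has index zero \cite{AIP}; see also \cite{BFI,AI}. To our knowledge, uniqueness for general convex inclusions has remained open in every dimension since \cite{FI}. We refer to \cite[Chapter 4]{IsaBook} for an account of the problem.

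In this paper we show that the answer is negative in all dimensions $n\geq3$. The failure is local: there are continuous families of strictly convex inclusions with the same measurement. It occurs for every $\Omega$ and for every contrast, however small. In $\R^3$ it persists for two independent voltages, and in higher dimensions for any prescribed number of them.

One ingredient, the approximation step, follows an idea of Bl{\aa}sten and Liu \cite{BL}. They take a transmission eigenfunction, which exists only on the scatterer, and approximate it by entire incident waves, whose scattered fields are then arbitrarily small. Comparing this with a lower bound coming from a corner, they conclude, under a condition on the approximation, that the eigenfunction vanishes there. The survey \cite{CV} describes later work on that theme. We also begin with a solution of the transmission conditions that exists only near the scatterer, and approximate it by fields with an entire incident part. In our setting, however, vanishing and geometry are linked in the opposite direction. We arrange for the gradient of the interior field to vanish in a suitable way, and show that this makes the interface flexible. The approximation error can then be removed exactly by moving the interface, and free parameters are left over.

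The second ingredient comes from the planar theory \cite{BFI,AIP}, where the linearized inverse problem is a Riemann--Hilbert problem whose index is governed by the critical points of the potential. A planar harmonic function has only saddles, and these can only lower the index. In space, the meridian profile $U(\rho,z)$ of a harmonic function $U(\rho,z)\cos m\phi$ can have positive local minima. We prove that each minimum raises the index by two, and that a sufficiently flat convex body can contain any number of minima and no saddle.

Section \ref{sec:prelim} fixes the notation and defines admissible interior fields. The main results are stated in Section \ref{sec:results}. Section \ref{sec:aux} contains the index computation and a density result. The two theorems are proved in Sections \ref{sec:families} and \ref{sec:flat}, and Section \ref{sec:discussion} describes what remains open.

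\section{Preliminaries}\label{sec:prelim}

We first describe the geometric setting and reduce the transmission conditions to an equation on a planar curve. We then recall the approximation theorem that we need and introduce admissible pairs.

\subsection{Background assumptions}\label{subsec:background}

The phrase ``background assumptions'' refers to the contents of this subsection. Fix $n\geq3$, $k>0$ with $k\neq1$, an integer $m\geq1$ and a non-integer $s>2$. Put
\[
d=n+2m .
\]
Points of $\R^d$ are written $x=(x',z)$ with $x'\in\R^{d-1}$, and $\rho=\abs{x'}$. We regard $\R^2\subset\R^n\subset\R^d$ as nested coordinate subspaces containing the $z$-axis. In the meridian plane $\R^2$ we use coordinates $(\rho,z)$ and allow $\rho$ to be negative. A set or a function is \emph{axisymmetric} if it is invariant under $O(d-1)$ acting on $x'$. An axisymmetric function is identified with its restriction to $\R^2$, which is even in $\rho$. It is harmonic in $\R^d$ when
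\begin{equation}\label{eq:axi}
v_{\rho\rho}+\frac{d-2}{\rho}v_\rho+v_{zz}=0 .
\end{equation}
Unless stated otherwise, ``harmonic'' refers to $\R^d$.

Let $E\subset\R^d$ be a bounded axisymmetric convex domain containing the origin, whose boundary is real-analytic with positive principal curvatures. Put $M=E\cap\R^2$, $M_+=M\cap\{\rho>0\}$ and $\Gamma=\partial M$. For small real $\mu$, let $E^\mu$ be the set of points whose signed distance to $\partial E$, negative inside, is less than $\mu$.

We parametrize $\Gamma$ counterclockwise by $\gamma:\T=\R/2\pi\Z\to\Gamma$, using the boundary values of a Riemann map of the unit disc onto $M$. We choose the map so that $\gamma(0)$ and $\gamma(\pi)$ are the lower and upper points on the axis and $\gamma(-\theta)$ is the mirror image of $\gamma(\theta)$. The Dirichlet-to-Neumann map of the planar Laplacian in $M$ is then $\abs{\gamma'}^{-1}\abs{\partial}$, where $\abs{\partial}e^{ip\theta}=\abs{p}e^{ip\theta}$. We write $\tau$ and $\nu=(\nu_\rho,\nu_z)$ for the unit tangent and the outer unit normal. On $\Gamma$ the functions $\rho$ and $\nu_\rho$ are odd in $\theta$, and $\rho$ has simple zeros at $0$ and $\pi$ and no others.

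Let $X$ be the closure of the smooth even real functions in the H\"older space $C^s(\T)$. Let $Z$ be the closure of the smooth odd real functions in $C^{s-1}(\T)$. Even functions in $C^s(\T)$ correspond, with equivalent norms, to axisymmetric functions in $C^s(\partial E)$. Only the two poles need comment. Near a pole, subtract the Taylor polynomial in $\rho$, which is a polynomial in $\abs{x'}^2$. The remainder $r$ satisfies $\abs{r^{(i)}(\rho)}\leq C\abs{\rho}^{s-i}$ for $i<s$, and rescaling on dyadic annuli gives $r(\abs{x'})\in C^s$.

For small $\delta\in X$, let $E_\delta$ be the domain bounded by $\{x+\delta(x)\nu(x):x\in\partial E\}$. Its meridian curve is $\gamma_\delta=\gamma+\delta\nu$, with normal $\nu_\delta$. The inclusions that we construct are
\[
D_\delta=E_\delta\cap\R^n .
\]
For small $\delta$ they are convex, with $C^s$ boundaries of positive curvature, and different $\delta$ give different inclusions.

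\subsection{The transmission problem}

Let $D\subset\R^n$ be a bounded inclusion and $H$ a harmonic polynomial on $\R^n$. We denote by $u_{D,H}\in H^1_{\rm loc}(\R^n)$ the solution of
\begin{equation}\label{eq:whole}
\nabla\cdot(\sigma_D\nabla u)=0\ \ \mbox{in}\ \ \R^n,\qquad u-H\to0\ \ \mbox{as}\ \ \abs{x}\to\infty .
\end{equation}
It is unique by the maximum principle.

Let $\mathcal Y_m$ be the space of real homogeneous harmonic polynomials of degree $m$ in $x'\in\R^{n-1}$. Its dimension is $2$ if $n=3$, and at least $2m+1$ if $n\geq4$. For an axisymmetric function $v$, define the planar vector field
\begin{equation}\label{eq:V}
\V[v]=(\rho v_\rho+mv,\ \rho v_z)=\rho^{1-m}\nabla(\rho^mv).
\end{equation}
For $Y\in\mathcal Y_m$, Euler's identity $x'\cdot\nabla Y=mY$ gives the classical relations
\begin{equation}\label{eq:shift}
\Delta_{\R^n}(Yv)=Y\Delta_{\R^d}v,\qquad
\partial_\nu(Yv)=\frac{Y}{\rho}\,\V[v]\cdot\nu ,
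\end{equation}
the second on any hypersurface of revolution, away from the axis.

Suppose that $g$ is axisymmetric and harmonic near $\partial E_\delta$, or harmonic outside $\overline{E_\delta}$ and of class $C^s$ up to the boundary. Let $w_\delta$ be the harmonic function in $E_\delta$ that equals $g$ on $\partial E_\delta$. We define the \emph{residual}
\begin{equation}\label{eq:res}
\Res(\delta,g)=\Big(\big(k\V[w_\delta]-\V[g]\big)\circ\gamma_\delta\Big)\cdot\nu_\delta .
\end{equation}
It is an odd function on $\T$, and it is linear in $g$.

\begin{lemma}\label{lem:glue}
Let $g=h+g^-$, where $h$ is an axisymmetric harmonic polynomial and $g^-$ is axisymmetric, harmonic outside $\overline{E_\delta}$, of class $C^s$ up to the boundary, and tends to zero at infinity. If $\Res(\delta,g)=0$, then for every $Y\in\mathcal Y_m$
\[
u_{D_\delta,Yh}=Yg\quad\mbox{in}\ \ \R^n\setminus D_\delta .
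\]
\end{lemma}

\begin{proof}
Let $u=Yw_\delta$ in $D_\delta$ and $u=Yg$ outside. By \eqref{eq:shift}, $u$ is harmonic in $\R^n$ on both sides of $\partial D_\delta$, and both $u$ and $\sigma_{D_\delta}\partial_\nu u$ are continuous across it. Since $g^-=O(\abs{x}^{2-d})$, we have $u-Yh=O(\abs{x}^{2-n-m})$. So $u$ solves \eqref{eq:whole}.
\end{proof}

\subsection{Harmonic approximation}

The following case of the Runge--Walsh theorem plays the role that Herglotz approximation plays in \cite{BL}.

\begin{theorem}[{see \cite[Section 2.6]{AG}}]\label{thm:runge}
A harmonic function in a bounded convex domain of $\R^d$ can be approximated, uniformly on compact subsets, by harmonic polynomials.
\end{theorem}

If the domain and the function are axisymmetric, then averaging over $O(d-1)$ makes the polynomials axisymmetric too.

\subsection{Admissible pairs}

\begin{definition}\label{def:adm}
Let $v$ be real, axisymmetric and harmonic near $\overline E$. The pair $(E,v)$ is \emph{admissible} if
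\begin{enumerate}
\item $v>0$ on the intersection of $\overline E$ with the axis;
\item $\V[v]\neq0$ on $\Gamma$.
\end{enumerate}
Its \emph{degree} is the Brouwer degree of $\V[v]$ on $M_+$.
\end{definition}

On the axis $\V[v]=(mv,0)$, so $\V[v]$ has no zero on $\partial M_+$ and the degree is defined. If $\rho^mv$ has only nondegenerate critical points in $M_+$, then by \eqref{eq:V} the degree is the number of its local extrema minus the number of its saddles.

Given an admissible pair, let $g_0$ be the harmonic function near $\partial E$ with Cauchy data
\begin{equation}\label{eq:g0}
g_0=v,\qquad \partial_\nu g_0=k\partial_\nu v+(k-1)m\frac{\nu_\rho}{\rho}v\qquad\mbox{on}\ \ \partial E .
\end{equation}
These data are analytic, because $\nu_\rho/\rho$ is even and analytic. Thus $g_0$ exists by the Cauchy--Kovalevskaya theorem, and it is axisymmetric by uniqueness. The conditions \eqref{eq:g0} say that $w_0=v$ and $\Res(0,g_0)=0$. In general $g_0$ exists only in a thin shell around $\partial E$.

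\section{Statement of the main results}\label{sec:results}

\begin{theorem}\label{thm:family}
Let the background assumptions hold, let $(E,v)$ be admissible of degree $j\geq1$, and let $\varepsilon>0$. Then there are a nonzero axisymmetric harmonic polynomial $h$, a smooth embedding $t\mapsto\delta_t$ of the open unit ball of $\R^{2j}$ into $\{\delta\in X:\norm{\delta}<\varepsilon\}$, and a function $g$ independent of $t$, such that
\begin{equation}\label{eq:same}
u_{D_{\delta_t},Yh}=Yg\quad\mbox{in}\ \ \R^n\setminus D_{\delta_t}
\end{equation}
for all $t$ and all $Y\in\mathcal Y_m$. The same conclusion holds, with another embedding and another $g$, for every axisymmetric harmonic polynomial that is uniformly close enough to $h$ on $\{x:\dist(x,E)\leq1\}$.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, let $k>0$, $k\neq1$, and let $\ell\geq2$ and $N\geq1$ be integers. Then there are
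\begin{enumerate}
\item pairwise distinct convex domains $D_t\Subset\Omega$, depending smoothly on $t$ in the open unit ball of $\R^N$, whose boundaries are of class $C^\ell$ and have positive principal curvatures;
\item a linear space $\mathcal F\subset H^{1/2}(\partial\Omega)$ containing no nonzero constant, with $\dim\mathcal F=2$ if $n=3$ and $\dim\mathcal F\geq N$ if $n\geq4$,
\end{enumerate}
such that $\mathcal N_{D_t}f$ is independent of $t$ for every $f\in\mathcal F$.
\end{theorem}

\begin{remark}
The proof shows that the $D_t$ can be taken arbitrarily close in $C^\ell$ to a scaled copy of any analytic convex body of revolution with positive curvature, once that body has been compressed enough along its axis. Flat spheroids are an example. The inclusions can also be taken arbitrarily small, so the distance condition of \cite{FI} does not restore uniqueness.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

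Throughout this section the background assumptions hold and $(E,v)$ is admissible. We show that the residual is a smooth map, compute the index of its derivative in $\delta$, and prove that a complement to the range can be produced by changing the decaying part of $g$. We use Schauder theory \cite[Chapter 6]{GT} and the boundedness of classical pseudodifferential operators on H\"older spaces of non-integer order \cite[Chapter 13]{Tay}.

For small $\mu>0$, let $\mathcal H_\mu$ be the Banach space of bounded real axisymmetric harmonic functions on the shell $E^\mu\setminus\overline{E^{-\mu}}$, with the supremum norm. We always take $\mu$ so small that $g_0\in\mathcal H_\mu$. Put
\[
p=\V[v]\cdot\tau,\qquad q=\V[v]\cdot\nu\qquad\mbox{on}\ \ \Gamma .
\]
Then $p$ is even, $q$ is odd, and they have no common zero. For $\varphi\in X$, let $P\varphi$ be its harmonic extension to $E\subset\R^d$.

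\begin{proposition}\label{prop:smooth}
The residual is a $C^\infty$ map from a neighbourhood of $\{0\}\times\mathcal H_\mu$ in $X\times\mathcal H_\mu$ to $Z$. Its derivative with respect to $\delta$ at $(0,g_0)$ is
\begin{equation}\label{eq:L}
L\delta=k\,\V[P(\beta\delta)]\cdot\nu-(k-1)\frac{p}{\abs{\gamma'}}\delta'+\beta_1\delta ,
\end{equation}
where $\beta$ is smooth and even, $\rho\beta=(k-1)q$, and $\beta_1$ is smooth and odd.
\end{proposition}

\begin{proof}
Extend the vector field $\delta\nu$ harmonically from $\partial E$ to $E$, and add the identity. For small $\delta$ this gives an equivariant $C^s$ diffeomorphism $\Psi_\delta:\overline E\to\overline{E_\delta}$, affine in $\delta$. The pull-back of the Laplacian by $\Psi_\delta$ depends smoothly on $\delta$ as an operator from $C^s(\overline E)$ to $C^{s-2}(\overline E)$. Its Dirichlet problem is uniquely solvable in these spaces for $\delta=0$, and hence for small $\delta$. By interior estimates for harmonic functions, $g$ and its derivatives, composed with $\Psi_\delta|_{\partial E}$, depend smoothly on $(\delta,g)$ in $C^s(\partial E)$. Therefore $W_\delta=w_\delta\circ\Psi_\delta$ is smooth in $(\delta,g)$ with values in $C^s(\overline E)$, and $\Res$ is smooth with values in $C^{s-1}(\T)$. Smooth $\delta$ give smooth residuals, so by continuity $\Res$ takes values in $Z$.

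Now fix $g=g_0$, and let a dot denote the derivative at $0$ in the direction $\delta$. The function $\dot w=\dot W-\nabla v\cdot\dot\Psi$ belongs to $C^s(\overline E)$. It is harmonic, because it is the derivative of $w_\delta$ on compact subsets of $E$. On $\partial E$ we have $\dot W=\delta\,\partial_\nu g_0$. Thus $\dot w=P(\beta\delta)$ with $\beta=\partial_\nu g_0-\partial_\nu v$, and \eqref{eq:g0} gives $\rho\beta=(k-1)q$. The derivative of $(\nabla w_\delta)\circ\Psi_\delta$ on $\partial E$ is $\nabla\dot w+\delta\,\partial_\nu\nabla v$, and $\dot\nu=-\abs{\gamma'}^{-1}\delta'\tau$. Differentiating \eqref{eq:res} gives
\[
L\delta=k\V[\dot w]\cdot\nu-\frac{\delta'}{\abs{\gamma'}}\big(k\V[v]-\V[g_0]\big)\cdot\tau+\beta_1\delta ,
\]
where $\beta_1=\nu\cdot\partial_\nu(k\V[v]-\V[g_0])$. Since $g_0=v$ on $\Gamma$, we have $\V[g_0]\cdot\tau=\V[v]\cdot\tau=p$, and \eqref{eq:L} follows.
\end{proof}

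Equation \eqref{eq:axi} is singular on the axis. The next proposition shows that the factor $\rho$ in \eqref{eq:V} cancels this singularity up to a compact error.

\begin{proposition}\label{prop:flux}
The operator
\[
\varphi\longmapsto\V[P\varphi]\cdot\nu-\abs{\gamma'}^{-1}\abs{\partial}(\rho\varphi)
\]
is bounded from $X$ to $C^s(\T)$, and hence compact from $X$ to $Z$.
\end{proposition}

\begin{proof}
Let $w=P\varphi$. Its restriction to the meridian plane satisfies $\norm{w}_{C^s(\overline M)}\leq C\norm{\varphi}_X$. By \eqref{eq:axi},
\[
(\partial_\rho^2+\partial_z^2)(\rho w)=(4-d)w_\rho\in C^{s-1}(\overline M).
\]
Let $R$ solve the same planar Poisson equation in $M$ with $R=0$ on $\Gamma$. Then $\norm{R}_{C^{s+1}(\overline M)}\leq C\norm{\varphi}_X$, and $\rho w-R$ is the planar harmonic extension of $\rho\varphi$. Taking normal derivatives,
\[
\rho\,\partial_\nu w+\nu_\rho\varphi-\partial_\nu R=\abs{\gamma'}^{-1}\abs{\partial}(\rho\varphi).
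\]
Since $\V[w]\cdot\nu=\rho\,\partial_\nu w+m\nu_\rho\varphi$, the operator in question sends $\varphi$ to $(m-1)\nu_\rho\varphi+\partial_\nu R$. This is an odd function, bounded in $C^s(\T)$.
\end{proof}

We next prove a form of the classical index formula for the Riemann--Hilbert problem that takes parity into account.

\begin{proposition}\label{prop:circle}
Let $a:\T\to\mathbb C\setminus\{0\}$ be smooth, with $a(-\theta)=\overline{a(\theta)}$ and $a(0)>0$. Suppose that the argument of $a$ increases by $J\pi$ on $[0,\pi]$, where $J\geq0$ is an integer. Then
\[
A_a\delta=(\operatorname{Re}a)\,\delta'+(\operatorname{Im}a)\abs{\partial}\delta
\]
is a Fredholm operator from $X$ to $Z$ of index $J+1$.
\end{proposition}

\begin{proof}
The symbol of $A_a$ is $i\xi\overline a$ for $\xi>0$ and $i\xi a$ for $\xi<0$. So $A_a$ is elliptic of order one, and it is Fredholm between the closures of $C^\infty(\T)$ in $C^s$ and in $C^{s-1}$. It maps even functions to odd ones and odd functions to even ones. Hence its restriction $X\to Z$ is Fredholm.

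Write $a=e^{iJ\theta+b(\theta)}$, where $b$ is smooth and periodic and $b(-\theta)=\overline{b(\theta)}$. Replacing $b$ by $\lambda b$, $0\leq\lambda\leq1$, gives a norm-continuous path of Fredholm operators. We may therefore assume that $a=e^{iJ\theta}$. In that case
\[
A_a\cos l\theta=l\sin\big((J-l)\theta\big),\qquad l=0,1,2,\dots
\]
The range is closed and contains all sines, so $A_a$ is onto. A series $\sum c_l\cos l\theta$ lies in the kernel exactly when $(J+l)c_{J+l}=(J-l)c_{J-l}$ for $1\leq l\leq J$ and $c_l=0$ for $l>2J$. The coefficients $c_0,\dots,c_J$ are free and determine the others. The kernel thus has dimension $J+1$.
\end{proof}

\begin{proposition}\label{prop:index}
If $(E,v)$ has degree $j\geq1$, then $L:X\to Z$ is Fredholm of index $2j$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:flux} to $\varphi=\beta\delta$ in \eqref{eq:L}. The commutator $[\abs{\partial},q]$ has order zero. So, modulo compact operators,
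\[
L\delta\equiv\frac{k-1}{\abs{\gamma'}}\big(kq\abs{\partial}\delta-p\,\delta'\big)=-\frac{k-1}{\abs{\gamma'}}A_a\delta,\qquad a=p-ikq .
\]
Here $a(0)=mv(\gamma(0))>0$. As $k>0$, the argument of $a$ has the same increment on $[0,\pi]$ as that of $p-iq$.

Identify $(\rho,z)$ with $\rho+iz$. Then $\nu=-i\tau$, so $\V[v]=(p-iq)\tau$ on $\Gamma$. The argument of $\tau$ increases by $\pi$ on $[0,\pi]$. The direction of $\V[v]$ is constant on the part of $\partial M_+$ that lies on the axis, so its argument increases by $2\pi j$ along $\gamma([0,\pi])$. Hence $J=2j-1$, and Proposition \ref{prop:circle} gives the index $2j$.
\end{proof}

Finally, let $\mathcal G$ be the space of real axisymmetric functions that are harmonic in a neighbourhood of $\R^d\setminus E$ and tend to zero at infinity.

\begin{proposition}\label{prop:dense}
The subspace $\{\Res(0,g):g\in\mathcal G\}$ is dense in $Z$.
\end{proposition}

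\begin{proof}
For $\varphi\in C^\infty(\partial E)$, let $P\varphi$ and $P^e\varphi$ be its harmonic extensions to the interior and to the exterior of $E$, the latter decaying at infinity. The operator
\[
T\varphi=k\,\partial_\nu P\varphi-\partial_\nu P^e\varphi+(k-1)m\frac{\nu_\rho}{\rho}\varphi
\]
on $\partial E$ is self-adjoint and elliptic of order one, with principal symbol $(k+1)\abs{\xi}$. It commutes with $O(d-1)$. For axisymmetric $\varphi$ we have $\Res(0,P^e\varphi)=\rho\,T\varphi$.

If $\varphi$ is axisymmetric and $T\varphi=0$, then Lemma \ref{lem:glue} with $h=0$ gives $YP^e\varphi=u_{D_0,0}=0$ outside $D_0$ for all $Y\in\mathcal Y_m$. Hence $\varphi=0$. Every element of $\ker T$ therefore has zero average over $O(d-1)$, and so is orthogonal to all axisymmetric functions.

Let $\psi$ be smooth and odd. Then $\psi/\rho$ is smooth and even, and defines a smooth axisymmetric function on $\partial E$. By the Fredholm alternative and averaging, $T\varphi=\psi/\rho$ has a smooth axisymmetric solution. The function $g=P^e\varphi$ is smooth up to the boundary and $\Res(0,g)=\psi$. Since $E$ is convex and contains the origin, $g_\lambda(x)=g(\lambda x)$ belongs to $\mathcal G$ for $\lambda>1$. As $\lambda\downarrow1$, $g_\lambda$ and $\nabla g_\lambda$ converge to $g$ and $\nabla g$ in $C^\infty(\partial E)$. So $\Res(0,g_\lambda)\to\psi$ in $Z$. Smooth odd functions are dense in $Z$, which completes the proof.
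\end{proof}

\section{Families of inclusions with the same exterior field}\label{sec:families}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Let $r$ be the codimension of the range of $L$. By Proposition \ref{prop:index}, $K=\ker L$ has dimension $r+2j$. Choose a closed complement $X_1$ of $K$ in $X$. By Proposition \ref{prop:dense} there are $g_1,\dots,g_r\in\mathcal G$ such that
\begin{equation}\label{eq:split}
Z=L(X_1)\oplus\operatorname{span}\{\Res(0,g_1),\dots,\Res(0,g_r)\}.
\end{equation}
Fix $\mu\in(0,1/2)$ so small that $g_0,g_1,\dots,g_r$ are all harmonic near the closure of $E^{2\mu}\setminus E^{-2\mu}$. Green's formula in this shell gives
\[
g_0=h_0+g_0^- ,
\]
where $h_0$ is harmonic in $E^{2\mu}$, and $g_0^-$ is harmonic outside $\overline{E^{-2\mu}}$ and tends to zero at infinity. Both functions are axisymmetric.

For $\kappa\in K$, $\zeta\in X_1$, $c\in\R^r$ and $e\in\mathcal H_\mu$, consider the equation
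\begin{equation}\label{eq:ift}
\Res\Big(\kappa+\zeta,\ g_0+e+\sum_{i=1}^rc_ig_i\Big)=0 .
\end{equation}
It holds when all four variables vanish. There, the derivative of the left-hand side with respect to $(\zeta,c)$ is
\[
(\zeta,c)\longmapsto L\zeta+\sum_{i=1}^rc_i\Res(0,g_i),
\]
which is an isomorphism from $X_1\times\R^r$ onto $Z$ by \eqref{eq:split}. Proposition \ref{prop:smooth} and the implicit function theorem give $\eta>0$ and smooth maps $\zeta(\kappa,e)$, $c(\kappa,e)$ that vanish at $(0,0)$ and solve \eqref{eq:ift} for $\norm{\kappa}<\eta$ and $\norm{e}<\eta$. After decreasing $\eta$, every $\delta=\kappa+\zeta(\kappa,e)$ has norm less than $\varepsilon$, and $\partial E_\delta$ lies in $E^{\mu/2}\setminus\overline{E^{-\mu/2}}$.

We now pass from the local solution to a global one. By Theorem \ref{thm:runge} there are axisymmetric harmonic polynomials $h$ with
\begin{equation}\label{eq:close}
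\sup_{E^\mu}\abs{h-h_0}<\eta .
\end{equation}
This condition is open under uniform perturbation on $\{\dist(x,E)\leq1\}$, and in particular it is met by some $h\neq0$. Fix any $h$ satisfying \eqref{eq:close} and put $e=h-h_0$. Then $g_0+e=h+g_0^-$.

The smooth map $\kappa\mapsto c(\kappa,e)$ sends a ball of dimension $r+2j$ into $\R^r$. Near a point where its rank is maximal, the rank is constant and at most $r$. By the constant rank theorem, the fibre through that point contains a smoothly embedded ball $\{\kappa_t\}$ of dimension $2j$. Let $c^*$ be the value of $c$ on this fibre, and put
\[
\delta_t=\kappa_t+\zeta(\kappa_t,e),\qquad g=h+g_0^-+\sum_{i=1}^rc_i^*g_i .
\]
The map $t\mapsto\delta_t$ is an embedding, because its projection to $K$ is one. The function $g$ does not depend on $t$. The difference $g-h$ is harmonic outside $\overline{E^{-2\mu}}$ and tends to zero at infinity. By \eqref{eq:ift}, $\Res(\delta_t,g)=0$ for all $t$, and Lemma \ref{lem:glue} gives \eqref{eq:same}.
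\end{proof}

\section{Nonuniqueness for flat convex inclusions}\label{sec:flat}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a non-integer $s>\ell$ and an integer $j$ with $2j\geq N$. Take $m=1$ if $n=3$, and $m=N$ if $n\geq4$. We first construct an admissible pair of degree $j$.

Fix $0<r_1<\dots<r_j<1$. For a small $\eta>0$, define the even polynomials
\[
Q(\rho)=\prod_{i=1}^j(\rho^2-r_i^2),\qquad C=Q\,(Q+\eta\rho Q'),
\]
\[
A(\rho)=\rho^{-m}\int_0^\rho y^{m-1}C(y)\,dy .
\]
Thus $\rho A'+mA=C$. Let $\Delta'$ be the Laplacian in $x'\in\R^{d-1}$, and put
\[
v=\sum_{l\geq0}(-1)^l\left(\frac{z^{2l}}{(2l)!}(\Delta')^lA+\eta\frac{z^{2l+1}}{(2l+1)!}(\Delta')^lQ\right).
\]
The sum is finite, and $v$ is an axisymmetric harmonic polynomial with $v=A$ and $v_z=\eta Q$ on $z=0$. Consequently
\begin{equation}\label{eq:Vline}
\V[v](\rho,0)=\big(C(\rho),\ \eta\rho Q(\rho)\big).
\end{equation}
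We have $mv(0,0)=C(0)=Q(0)^2>0$. So the zeros of $\V[v]$ on the segment $I=[0,1]\times\{0\}$ are exactly the points $(r_i,0)$.

We claim that these points are nondegenerate minima of $U=\rho^mv$ when $\eta$ is small. Equation \eqref{eq:axi} is equivalent to
\begin{equation}\label{eq:U}
U_{\rho\rho}+\frac{n-2}{\rho}U_\rho+U_{zz}=\frac{m(m+n-3)}{\rho^2}U .
\end{equation}
By \eqref{eq:V} and \eqref{eq:Vline}, at $(r_i,0)$ we have
\[
U_{\rho\rho}=\eta\,r_i^mQ'(r_i)^2>0,\qquad U_{\rho z}=\eta\,r_i^mQ'(r_i),
\]
\[
U=\int_0^{r_i}y^{m-1}Q(y)^2\,dy+O(\eta).
\]
Since $n\geq3$, the coefficient $m(m+n-3)$ is positive. Hence \eqref{eq:U} gives $U_{zz}=\omega_i+O(\eta)$ at that point, with $\omega_i>0$ independent of $\eta$. The determinant of the Hessian is
\[
\eta\,r_i^mQ'(r_i)^2\omega_i+O(\eta^2),
\]
which is positive for small $\eta$. This proves the claim. Fix such an $\eta$.

The zeros $(r_i,0)$ are isolated, so they are the only zeros of $\V[v]$ in some neighbourhood $\mathcal U$ of $I$ in $\R^2$. Shrinking $\mathcal U$, we also have $v>0$ on its intersection with the axis. Now take any body $E_1$ as in Section \ref{subsec:background}, for instance the unit ball. Scale and translate it so that the maximum of $\rho$ on $\overline{E_1}$ is $1$ and is attained at $z=0$. Put
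\[
E=\{(x',bz):(x',z)\in E_1\}.
\]
For small $b>0$ we have $\overline{M_+}\subset\mathcal U$, and all the points $(r_i,0)$ lie in $M_+$. The pair $(E,v)$ is therefore admissible of degree $j$.

Apply Theorem \ref{thm:family} with $\varepsilon$ so small that all $D_{\delta_t}$ are convex with positive curvature and lie in a fixed ball. Restrict $t$ to the unit ball of $\R^N\subset\R^{2j}$, and put $D_t=D_{\delta_t}$. The conductivity equation is invariant under translations and dilations, so we may assume that $\Omega$ contains the closure of that fixed ball. Define
\[
\mathcal F=\{(Yg)|_{\partial\Omega}:Y\in\mathcal Y_m\}.
\]
For $f=(Yg)|_{\partial\Omega}$, the solution of \eqref{eq:eit} with $D=D_t$ is the restriction of $u_{D_t,Yh}$ to $\Omega$. By \eqref{eq:same} it equals $Yg$ near $\partial\Omega$. Hence $\mathcal N_{D_t}f=\partial_\nu(Yg)|_{\partial\Omega}$ for every $t$.

It remains to find the dimension of $\mathcal F$ and to exclude constants. Suppose that $(Yg)|_{\partial\Omega}$ is constant. Then $u_{D_t,Yh}$ is constant in $\Omega$, and by analytic continuation it is constant in $\R^n$. By \eqref{eq:whole}, the polynomial $Yh$ is constant too. It vanishes on the axis, so $Yh=0$, and $Y=0$ because $h\neq0$. Thus $\mathcal F$ contains no nonzero constant, and $\dim\mathcal F=\dim\mathcal Y_m$. This number is $2$ if $n=3$ and at least $N$ if $n\geq4$.
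\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that convexity does not give uniqueness in the inverse conductivity problem with one measurement when $n\geq3$. Each inclusion $D_t$ in Theorem \ref{thm:main} is a limit of other convex inclusions with the same data, so local uniqueness fails as well. In particular, the theorems for convex polyhedra \cite{FI} and for balls \cite{KS}, which allow arbitrary nontrivial data, have no analogue for general convex bodies. The examples exist for $k$ arbitrarily close to $1$. This does not conflict with Novikov's theorem, since our fields are far from uniform.

The role of the dimension can be seen in \eqref{eq:U}. The only planar case is $n=2$, $m=1$, and there the right-hand side vanishes. The profile is then harmonic, it has no local extrema, and the degree cannot be positive. This agrees with the planar local uniqueness theorem of \cite{AIP}. Topological restrictions on planar conductivity solutions are known to break down in space in other problems too; an example is the change of sign of the corrector determinant found in \cite{BMN}.

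Our results have three limitations. First, they say nothing about global uniqueness for convex inclusions in the plane. Second, the voltages are constructed together with the inclusions. Theorem \ref{thm:family} gives an open set of bad backgrounds within each symmetry class, but we do not show that every voltage fails. Whether a well-chosen voltage, such as a linear one, determines all convex inclusions is not decided here. Third, in $\R^3$ the method gives two voltages and no more, because $\dim\mathcal Y_m=2$ for every $m$. We do not know whether any three voltages that are linearly independent modulo constants determine a convex inclusion in $\R^3$.

\end{document}
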